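\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{KV}{Vanishing Theorem}
\newtheorem*{CT}{Cone Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\numberwithin{equation}{section}

\title[On very ampleness for Calabi--Yau threefolds]{On very ampleness for
Calabi--Yau threefolds and threefolds with nef anticanonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

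Let $X$ be a smooth complex projective variety and $L$ an ample divisor on $X$.
A basic problem is to find the least multiples of $L$ which are base point free
or very ample. On an abelian variety, $|2L|$ is free and $3L$ is very ample by
the theorem of Lefschetz. Saint-Donat \cite{SD} proved the same for K3
surfaces. One asks whether these two statements persist on Calabi--Yau
threefolds. Fujita's conjecture \cite{Fuj} predicts only that $|4L|$ is free
and that $5L$ is very ample. The known results are as follows.

\begin{thm}
Let $X$ be a smooth projective threefold with $K_X\sim0$ and $h^1(\cO_X)=0$,
and let $L$ be an ample divisor on $X$.
\begin{enumerate}
\item[(i)] {\rm(\cite{EL,Ka2})} $|mL|$ is free for $m\ge4$, and for $m\ge3$ if
$L^3\ge2$.
\item[(ii)] {\rm(\cite{GP}, improving the bound $m\ge10$ of \cite{OP})} $mL$ is
very ample for $m\ge8$, and for $m\ge6$ if $L^3\ge2$.
\item[(iii)] {\rm(\cite{GP})} If $|L|$ itself is free, then $3L$ is very ample
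unless $|L|$ defines a double cover of $\bP^3$.
\end{enumerate}
\end{thm}

The recent theorems on Fujita's freeness conjecture in arbitrary dimension
\cite{Han,OAI} do not lower these bounds. In this paper we show that the theorem
of Lefschetz and Saint-Donat holds in dimension three as soon as $L^3$ exceeds
an absolute constant. Nothing is assumed about the base locus of $|L|$, or about
the degrees of curves and surfaces in $X$. The result covers every threefold
whose anticanonical class is nef.

\begin{thm}\label{main}
Let $X$ be a smooth projective threefold with $-K_X$ nef, for instance with
$K_X\equiv0$. Let $L$ be an ample divisor and $P$ a nef divisor on $X$.
\begin{enumerate}
\item If $L^3>13824$, then $|2L+P|$ is base point free.
\item If $L^3>27648$, then $3L+P$ is very ample.
\end{enumerate}
\end{thm}

The multiples $2$ and $3$ cannot be lowered, however large $L^3$ is
(Example~\ref{sharp}). The size of the constants is due to surfaces of degree
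one. Without such surfaces we can do better.

\begin{thm}\label{second}
In Theorem~\ref{main}, suppose that $L^2\cdot F\ge2$ for every prime divisor $F$
on $X$. Then {\rm(1)} holds for $L^3>216$ and {\rm(2)} holds for $L^3>432$.
\end{thm}

\begin{cor}\label{bounded}
Outside finitely many deformation families of smooth polarized threefolds
$(X,L)$ with $-K_X$ nef, the system $|mL|$ is free for all $m\ge2$ and $mL$ is
very ample for all $m\ge3$.
\end{cor}

Some condition on $L^3$ is necessary in (2) (Example~\ref{octic}). We do not
claim that our constants are optimal, and we do not determine the exceptions of
small degree.

Here is the plan of the proof. Since $L^3$ is large, a small fraction of $L$ is
enough to produce a multiplier ideal vanishing on a given subscheme of length
one or two. We filter $\cO_X$ down to this ideal, one component of a log
resolution at a time, and lift sections from each graded piece by the
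Kawamata--Viehweg vanishing theorem. Lifting sections of rounded
$\bQ$-divisors from a curve to a surface and then to a threefold is a
well-known technique; see \cite{EL,Ka2} and, for pluricanonical systems,
\cite{Ch}. The difficulty with tangent vectors is that the graded pieces may be
supported on very singular curves and surfaces. In section~2 we handle the
curves by means of the freeness of $|2L|$, and we reduce the surfaces to
curves. The required inequality just fails for certain surfaces of degree one.
In section~3 we bound the nef threshold of such a surface, and in section~4 we
use this bound to change the filtration and finish the proofs.

\section{On restrictions to curves and surfaces}

We use the following form of the vanishing theorem.

\begin{KV}[\cite{Ka1,Vi}]
Let $Y$ be a smooth projective variety and $\Lambda$ an integral divisor with
$\Lambda\equiv N+\Phi$. Assume that $N$ is a nef and big $\bQ$-divisor, and that
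$\Phi$ is an effective $\bQ$-divisor with $\fl\Phi=0$ and simple normal crossing
support. Then $H^i(Y,K_Y+\Lambda)=0$ for $i>0$. If $\dim Y=2$, the assumption on
the support of $\Phi$ may be dropped {\rm(\cite[Theorem~5.1]{Sa1})}.
\end{KV}

If $\nu$ is a morphism from $Y$ to a projective variety, then also
$R^i\nu_*\cO_Y(K_Y+\Lambda)=0$ for $i>0$. This follows by adding to $\Lambda$
the pull-back of a sufficiently ample divisor.

Throughout this section $X$, $L$ and $P$ are as in Theorem~\ref{main}. We fix a
subscheme $\xi\subset X$ of length $\ell\in\{1,2\}$, with ideal $I_\xi$, and put
\[
m=\ell+1,\qquad M=mL+P,\qquad Q=P-K_X .
\]
Thus $Q$ is nef and $M-K_X=mL+Q$. We make the following standing assumption.
\begin{equation}\label{stand}
\text{If $\ell=2$, then $|2L|$ is base point free.}
\end{equation}

\begin{defn}
Let $I'\subset I$ be ideal sheaves on $X$. For the subquotient $\cG=I/I'$ of
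$\cO_X$ put
\[
T(\cG)=(I+I_\xi)/(I'+I_\xi).
\]
This is a quotient of $\cG$ of length at most $\ell$. We call $\cG$ \emph{good}
if $H^0(\cG(M))\to H^0(T(\cG)(M))$ is surjective.
\end{defn}

Our aim is to prove that $\cO_X$ is good. Clearly $\cG$ is good if its support
is finite or if $T(\cG)=0$.

\begin{lem}\label{ext}
Let $I''\subset I'\subset I$ be ideal sheaves. If $I/I'$ and $I'/I''$ are good
and $H^1((I'/I'')(M))=0$, then $I/I''$ is good.
\end{lem}

\begin{proof}
The sequence $0\to T(I'/I'')\to T(I/I'')\to T(I/I')\to0$ is exact, and every
section of $(I/I')(M)$ lifts to $(I/I'')(M)$.
\end{proof}

\begin{lem}\label{curve}
Let $C$ be an integral projective Gorenstein curve and $\nu\colon C\to X$ a
non-constant morphism. Let $\cF$ be a locally free sheaf on $C$ such that
$H^1(\cF\otimes\cA^{-1})=0$ for every line bundle $\cA$ with
$\deg\cA\le\ell\deg\nu^*L$. Then every subquotient $\cG=I/I'$ with
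$\cG(M)\cong\nu_*\cF$ is good.
\end{lem}

\begin{proof}
We may assume that $T(\cG)\ne0$.

\emph{Case 1. $T(\cG)$ has length $\ell$.} Then $I'\subset I_\xi$, and
$I=\cO_X$ near $\xi$. So $\nu_*\cF\cong\cO_X/I'$ near $\xi$. The
$\cO_X$-algebra $\nu_*\cO_C$ acts faithfully on this cyclic module, and hence
equals $\cO_X/I'$ near $\xi$. Therefore $\nu$ is a closed embedding over a
neighbourhood of $\xi$, the sheaf $\cF$ has rank one, and $\xi$ is a subscheme
of $C$.

Since $H^1(\omega_C)\ne0$, the line bundle $\cA=\cF\otimes\omega_C^{-1}$ has
degree greater than $\ell$. Hence
\[
\chi(I_{\xi,C}\otimes\cF)\ge p_a(C)>\chi(\omega_C).
\]
A non-zero homomorphism $I_{\xi,C}\otimes\cF\to\omega_C$ would be injective with
cokernel of finite length, so there is none. By duality
$H^1(I_{\xi,C}\otimes\cF)=0$ (cf.\ \cite{CFHR}). Thus $\cG$ is good.

\emph{Case 2. $\ell=2$ and $T(\cG)$ has length one.} Let $x$ be the support of
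$T(\cG)$. By \eqref{stand}, $|2L|$ defines a finite morphism. So there is a
section $\sigma$ of $2L$ which vanishes at $x$ but not identically on $\nu(C)$.
As $H^1(\cF(-2\nu^*L))=0$, the space $H^0(\cF)$ maps onto the sheaf of finite
length $\cF/\sigma\cF$. The latter maps onto $T(\cG)(M)$, because $\sigma$
annihilates $T(\cG)$.
\end{proof}

The next lemma is a variant of Sakai's proof of Reider's theorem by Zariski
decomposition \cite{Sa2}; see also \cite{EL,Mas,En}. It cuts a surface into
curves on which a definite amount of positivity remains.

\begin{lem}\label{surface}
Let $S$ be a smooth projective surface and $\Lambda$ an integral divisor with
$\Lambda\equiv H+A+\Phi$. Here $H$, $A$, $\Phi$ are $\bQ$-divisors, $H$ is nef
and big, $A$ is ample, and $\Phi$ is effective with $\fl\Phi=0$. Let
$0<\theta<\frac12$, and let $W$ be an effective $\bQ$-divisor with
\[
H\cdot W=0,\qquad -W^2\le4\theta(1-\theta)H^2 .
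\]
Then there are integral divisors $0=\Xi_0<\Xi_1<\dots<\Xi_r$, with $r\ge0$ and
$\Xi_r\ge\fl{\Phi+W}$, such that:
\begin{enumerate}
\item[(a)] for $1\le i\le r$, the difference $C_i=\Xi_i-\Xi_{i-1}$ is an
integral curve, and $(\Lambda-\Xi_i)\cdot C_i>(1-\theta)H\cdot C_i$;
\item[(b)] $H^1(S,K_S+\Lambda-\Xi_i+G)=0$ for $0\le i\le r$ and every nef
integral divisor $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D=H-W$. Then $D^2\ge(1-2\theta)^2H^2>0$ and $D\cdot H>0$, so $D$ is big.
Let $D=D^++N$ be its Zariski decomposition, and put $y=H\cdot N/H^2$. From
$D\cdot N=N^2$ and the Hodge index theorem we get
\[
H\cdot N=\bigl(N+\tfrac12W\bigr)^2-\tfrac14W^2
\le\frac{(H\cdot N)^2}{H^2}+\theta(1-\theta)H^2 .
\]
This says $y(1-y)\le\theta(1-\theta)$. The class $D^+-N$ has square $D^2>0$ and
meets $D^+$ positively, so it meets $H$ positively. As
$H\cdot(D^++N)=H^2$, we obtain $y<\frac12$. Hence $y\le\theta$.

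Put $\Xi=\fl{\Phi+W+N}$, and let $\Xi'$ be any integral divisor with
$0<\Xi'\le\Xi$. Write $\Phi=\Phi'+\Phi''$, where $\Phi'$ is supported on $\Xi'$
and $\Phi''$ has no component in common with $\Xi'$. Then $\Omega=\Xi'-\Phi'$ is
effective, has the same support as $\Xi'$, and satisfies $\Omega\le W+N$. Thus
$H\cdot\Omega\le\theta H^2$, and
\[
\Omega^2\le\frac{(H\cdot\Omega)^2}{H^2}\le\theta H\cdot\Omega .
\]
It follows that
\[
(\Lambda-\Xi'-(1-\theta)H)\cdot\Omega=(\theta H-\Omega+A+\Phi'')\cdot\Omega>0 .
\]
So some component $C$ of $\Xi'$ satisfies
$(\Lambda-\Xi')\cdot C>(1-\theta)H\cdot C$. Starting from $\Xi_r=\Xi$ and
removing such components one by one, we obtain a sequence with property (a).

For $i=r$, property (b) follows from the Vanishing Theorem, because
\[
\Lambda-\Xi+G\equiv(D^++A+G)+\{\Phi+W+N\}.
\]
For smaller $i$ it follows by descending induction from the exact sequences
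\begin{multline}\label{seq}
0\to\cO_S(K_S+\Lambda-\Xi_i)\to\cO_S(K_S+\Lambda-\Xi_{i-1})\\
\to\omega_{C_i}(\Lambda-\Xi_i)\to0
\end{multline}
twisted by $G$, since $(\Lambda-\Xi_i+G)\cdot C_i>0$.
\end{proof}

We now construct the filtration. Fix a rational number $c$ with
\begin{equation}\label{vol}
0<c\le\tfrac12,\qquad c^3L^3>27\ell .
\end{equation}
At each point $x$ of $\xi$ there are local coordinates with
$I_\xi=(u,v,w^{\ell_x})$, and $\sum_x\ell_x=\ell$. So $\cO_X/I_\xi^{3k}$ has
length $\ell\binom{3k+2}{3}$. Choose a rational $\gamma<c$ with
$\gamma^3L^3>27\ell$. For $k$ large and divisible, Riemann--Roch gives a
non-zero section of $\cO_X(k\gamma L)\otimes I_\xi^{3k}$. Let $\Delta$ be its
divisor divided by $k$, so that $\Delta\equiv\gamma L$.

Let $X_1\to X$ be the weighted blow-up with weights $(\ell_x,\ell_x,1)$ at each
point $x$ of $\xi$, with exceptional divisors $E_x$. Then $E_x$ has discrepancy
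$2\ell_x$ and $E_x^3=1/\ell_x^2$. Moreover
\[
I_{\xi,x}=\{f:\ord_{E_x}f\ge\ell_x\},\qquad \ord_{E_x}\Delta\ge3\ell_x .
\]
Take a projective log resolution $\mu\colon Y\to X$ of $\Delta$ which dominates
$X_1$. Let $\Sigma$ be the simple normal crossing divisor formed by the
exceptional locus and the support of $\mu^*\Delta$. Let $\Gamma_x$ be the
pull-back of $\ell_xE_x$ to $Y$, so that $-\Gamma_x$ is $\mu$-nef. We write
$E_x$ also for its strict transform on $Y$.

Since $X$ is smooth, there is an effective $\mu$-exceptional divisor whose
negative is $\mu$-ample. Adding a small multiple of it to $\mu^*\Delta$, we
obtain a $\bQ$-divisor $\Theta$ supported on $\Sigma$ such that
\begin{equation}\label{theta}
\Theta\ge\mu^*\Delta,\qquad \mu_*\Theta=\Delta,\qquad
c\mu^*L-s\Theta\ \text{is ample for }0<s\le1 .
\end{equation}

For an effective $\bQ$-divisor $B$ supported on $\Sigma$, define the ideal
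\[
J(B)=\mu_*\cO_Y(K_{Y/X}-\fl B)\subset\cO_X .
\]
The discrepancy of $E_x$ and the description of $I_\xi$ above show that
\begin{equation}\label{contain}
J(B)\subset I_\xi\quad\text{if each $E_x$ has coefficient at least $3\ell_x$ in
$B$.}
\end{equation}
In particular $J(\Theta)\subset I_\xi$.

\begin{defn}
A \emph{step} is a pair $(B,E)$, where $B$ is an effective $\bQ$-divisor
supported on $\Sigma$ such that $\mu^*(M-K_X)-B$ is ample, and $E$ is a
component of $B$ whose coefficient is a positive integer. Its \emph{graded
piece} is
\[
\cG(B,E)=J(B-\varepsilon E)/J(B),\qquad 0<\varepsilon\ll1 .
\]
Let $Q'$ be a $\bQ$-divisor on $X$. The step is \emph{of type $Q'$} if
$\mu^*(cL+Q-Q')-B$ is ample and the restriction of $Q'$ to $\mu(E)$ is nef.
\end{defn}

For a step $(B,E)$, the Vanishing Theorem gives $H^1(J(B)(M))=0$ and
$R^1\mu_*\cO_Y(K_{Y/X}-\fl B)=0$. Writing $\nu=\mu|_E$, we therefore have
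\begin{equation}\label{piece}
\cG(B,E)(M)=\nu_*\cO_E(K_E+\Lambda),\qquad
\Lambda=(\mu^*(M-K_X)-\fl B)|_E .
\end{equation}

\begin{prop}\label{step}
Let $(B,E)$ be a step of type $Q'$, and put $F=\mu(E)$. Then $\cG(B,E)$ is good
in each of the following cases:
\begin{enumerate}
\item[(i)] $\dim F\le1$;
\item[(ii)] $\dim F=2$ and $L^2\cdot F\ge2$;
\item[(iii)] $\dim F=2$, $c=\frac18$, and $\xi$ is not a subscheme of $F$;
\item[(iv)] $\dim F=2$, $c=\frac18$, and $L\cdot Q'\cdot F\ge(m-c)/14$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\cG=\cG(B,E)$, $H=\nu^*((m-c)L+Q')$ and $\Phi=\{B\}|_E$. Then $\Phi$ has
simple normal crossing support, $\fl\Phi=0$, and
\[
\Lambda\equiv H+A+\Phi\quad\text{with $A$ ample.}
\]

If $F$ is a point, there is nothing to prove. If $F$ is a curve, let
$g\colon E\to C$ be the Stein factorization of $\nu$, and put
$\cF=g_*\cO_E(K_E+\Lambda)$. This is locally free on the smooth curve $C$. Let
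$\cA$ be a line bundle on $C$ with $\deg\cA\le\ell\deg L|_C$. As $m-c>\ell$, the
class $H-g^*\cA$ is nef. Hence
\[
H^1(C,\cF\otimes\cA^{-1})\subset H^1(E,K_E+\Lambda-g^*\cA)=0 ,
\]
and Lemma~\ref{curve} proves (i).

From now on $F$ is a surface, so $E$ is its strict transform and $H$ is nef and
big. Put
\[
d_x=\ord_{E_x}F,\qquad t_x=\max\Bigl\{0,\,3-\frac{d_x}{\ell_x}\Bigr\},\qquad
W=\sum_xt_x\Gamma_x|_E,\qquad \theta=\frac{1-c}{m-c}.
\]
Then $W$ is effective, $H\cdot W=0$, $0<\theta<\frac12$ and
$1-\theta=\ell/(m-c)$.

\emph{Claim 1. $-W^2\le4\theta(1-\theta)H^2$.}

Computing on $X_1$, we find $\Gamma_x^2\cdot E=-d_x\ell_x^2E_x^3=-d_x$. Since
$y(3-y)^2\le4$ for $0\le y\le3$, this gives
\[
-W^2=\sum_xt_x^2d_x\le4\sum_x\ell_x=4\ell .
\]
On the other hand, $Q'$ is nef on $F$, so
\begin{equation}\label{rhs}
4\theta(1-\theta)H^2\ge
4\ell(1-c)\Bigl(L^2\cdot F+\frac{2\,L\cdot Q'\cdot F}{m-c}\Bigr).
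\end{equation}
In case (ii) the right-hand side is at least $8\ell(1-c)\ge4\ell$. In case (iv)
it is at least $4\ell\cdot\frac78\cdot\frac87=4\ell$. In case (iii) we have
$d_x<\ell_x$ for some $x$. If $\ell=1$, then $W^2=0$. If $\xi$ consists of two
points, then $-W^2\le4$. If $\xi$ is a tangent vector, then $d_x\le1$ and
$-W^2\le\frac{25}4$. For $\ell=2$ the right-hand side of \eqref{rhs} is at least
$7$. This proves Claim~1.

\emph{Claim 2. The subsheaf $\nu_*\cO_E(K_E+\Lambda-\fl{\Phi+W})$ of $\cG(M)$
maps to zero in $T(\cG)(M)$.}

As $-B$ is $\mu$-ample, the negativity lemma gives
$B\ge\mu^*\mu_*B\ge\mu^*F$. Put $B'=B+\sum t_x\Gamma_x$. The coefficient of
$E_x$ in $B'$ is at least $d_x+t_x\ell_x\ge3\ell_x$. By \eqref{contain},
\[
J(B'-\varepsilon E)\subset I_\xi\cap J(B-\varepsilon E).
\]
The divisor $-B'$ is $\mu$-ample, so $R^1\mu_*\cO_Y(K_{Y/X}-\fl{B'})=0$. Since
$\Sigma$ has simple normal crossings, $\fl{B'}-\fl B$ restricts to
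$\fl{\Phi+W}$ on $E$. Hence $J(B'-\varepsilon E)(M)$ maps onto the subsheaf in
question, and Claim~2 follows.

By Claim~1 we can apply Lemma~\ref{surface} on $E$. Define subsheaves
$\cG=\cG_0\supset\dots\supset\cG_r$ by
\[
\cG_i(M)=\nu_*\cO_E(K_E+\Lambda-\Xi_i).
\]
Each $\cG_i$ is the quotient of an ideal by $J(B)$. Claim~2 says that
$T(\cG_r)=0$, so $\cG_r$ is good. Property (b) with $G=0$ gives
$H^1(\cG_i(M))=0$. With $G$ a large multiple of $\nu^*L$ it gives
$R^1\nu_*\cO_E(K_E+\Lambda-\Xi_i)=0$. So \eqref{seq} yields
\[
(\cG_{i-1}/\cG_i)(M)\cong\nu_*\omega_{C_i}(\Lambda-\Xi_i).
\]
If $\nu$ contracts $C_i$, this sheaf has finite support. Otherwise
Lemma~\ref{curve} applies to it, because by (a)
\[
(\Lambda-\Xi_i)\cdot C_i>(1-\theta)H\cdot C_i\ge\ell\,\nu^*L\cdot C_i .
\]
Thus every $\cG_{i-1}/\cG_i$ is good, and so is $\cG$ by Lemma~\ref{ext}.
\end{proof}

\section{On surfaces of degree one}

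In this section $X$ is a smooth projective threefold with $-K_X$ nef, $L$ is an
ample divisor with $L^3\ge2$, and $F$ is a prime divisor such that
\begin{equation}\label{special}
L^2\cdot F=1,\qquad K_X\cdot L\cdot F=0 .
\end{equation}
We put $a=-L\cdot F^2$.

\begin{lem}\label{class}
We have $a\ge1$, and $-F|_F$ is nef. On the normalization of $F$, the pull-back
of $2L$ is numerically equivalent to a base point free divisor.
\end{lem}

\begin{proof}
The nef divisor $-K_X|_F$ has degree zero against $L$, so it is numerically
trivial. Hence $K_F\equiv F|_F$ and $K_F\cdot L=-a$. The Hodge index theorem
gives $(L\cdot F^2)L^3\le(L^2\cdot F)^2=1$, so $a\ge0$. By Riemann--Roch,
$\chi(\cO_F(L))-\chi(\cO_F)=(1+a)/2$. So $a$ is odd, and $a\ge1$.

Let $S$ be the minimal resolution of the normalization of $F$, and denote the
pull-back of $L$ to $S$ again by $L$. The pull-back of $K_F$ is $K_S+R$ with
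$R$ effective. Therefore $K_S\cdot L\le-1$. If equality holds, then
$R\cdot L=0$. In that case $F$ is regular in codimension one, and hence normal.
Note also that $S$ contains no $(-1)$-curve on which $L$ has degree zero.

We claim that one of the following holds:
\begin{enumerate}
\item[($\alpha$)] the normalization of $F$ is $\bP^2$, and $L$ pulls back to a
line;
\item[($\beta$)] $F$ is normal and $-K_F\equiv L|_F$;
\item[($\gamma$)] $F=\bP(V)$ and $L|_F=\cO(1)$, where $V$ is an indecomposable
bundle of rank $2$ and degree $1$ on an elliptic curve.
\end{enumerate}
Suppose that $K_S+L$ is nef. Then $(K_S+L)\cdot L=0$, so $F$ is normal, and
$K_S+L\equiv0$ by the Hodge index theorem. This is case ($\beta$).

Otherwise $K_S+L$ is negative on an extremal ray, which cannot be spanned by a
$(-1)$-curve. If $S=\bP^2$, we are in case ($\alpha$). If not, $S$ is a
$\bP^1$-bundle over a curve of genus $g$, and $L\cdot f=1$ for a fibre $f$. So
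$S=\bP(V)$ and $L=\cO(1)$, with $V$ nef of degree $1$. From
$K_S\equiv-2L+(2g-1)f$ we get $K_S\cdot L=2g-3$, whence $g\le1$. For $g=0$
there would be a $(-1)$-curve of degree zero. Thus $g=1$ and $F$ is normal. If
$V$ is decomposable, the negative section $\sigma\equiv L-f$ is contracted in
$F$ and $-K_S\equiv L+\sigma$. This gives ($\beta$). If $V$ is indecomposable,
$L$ is ample on $S$, which gives ($\gamma$). The claim is proved.

In case ($\alpha$) both assertions are clear, since $-K_F$ pulls back to
$\cO(a)$. In case ($\beta$), $F$ is a normal Gorenstein surface with $-K_F$
ample and $K_F^2=1$. By \cite{HW} it is a sextic in $\bP(1,1,2,3)$, and
$|-2K_F|$ is free. In case ($\gamma$) the bundle $V$ is stable, so
$-K_F\equiv2L-f$ is nef. The ample divisor $2L-K_F$ has square $8$ and degree at
least $2$ on every curve. So $2L|_F$ is free by Reider's theorem \cite{Re}.
\end{proof}

We need the cone theorem for pairs which are not necessarily log canonical.

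\begin{CT}[{\cite[Theorem~1.1]{Fn}}]
Let $D$ be an effective $\bQ$-divisor on a smooth projective threefold $X$, and
let $Z$ be the locus where $(X,D)$ is not log canonical. Then
$\overline{NE}(X)$ is the sum of $\overline{NE}(X)_{K_X+D\ge0}$, the image of
$\overline{NE}(Z)$, and rays spanned by curves $C$ with
$0<-(K_X+D)\cdot C\le6$.
\end{CT}

Taking $D=0$, we see that $K_X+6L$ is nef.

\begin{prop}\label{nef}
Let $c>0$ be rational. Suppose that there is an effective $\bQ$-divisor
$\Delta'\equiv cL-F$ whose support does not contain $F$. Then $(12a+13c)L-F$ is
nef.
\end{prop}

\begin{proof}
Let $y\in F$. The free system of Lemma~\ref{class} defines a finite morphism on
the normalization of $F$. Take a general member through a point over $y$, and
let $C$ be its push-forward to $X$. This effective $1$-cycle passes through $y$
and has no component in the support of $\Delta'$. Therefore
\[
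\mult_y\Delta'\le\Delta'\cdot C=2L\cdot(cL-F)\cdot F=2(a+c).
\]
So $D=\Delta'/(2a+2c)$ has multiplicity at most $1$ at every point of $F$, and
$(X,D)$ is log canonical near $F$.

Thus the locus $Z$ of the Cone Theorem is disjoint from $F$. On $Z$ the divisor
$D$ is numerically a positive multiple of $L$, so $K_X+D+6L$ is nef on $Z$. By
the Cone Theorem it is nef on $X$. Adding $-K_X$, we find that $D+6L$ is nef.
Multiplying by $2a+2c$ gives the result.
\end{proof}

\section{Proof of Theorems 1 and 2}

We keep the notation of section~2. It suffices to show that $\cO_X$ is good for
every $\xi$. We treat $\ell=1$ first. This gives statement (1) and, for $P=0$,
the assumption \eqref{stand}. The same argument with $\ell=2$ then gives
statement (2).

We shall move a divisor $B$ along increasing piecewise linear paths, starting at
$B=0$, on which $\mu^*(M-K_X)-B$ is ample after the starting point. The divisor
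$\fl B$ jumps finitely many times. Suppose that at some point $B$ of the path
the coefficients of $E_1,\dots,E_k$ reach positive integers, these components
being numbered in any order we like. We split this jump into the steps
\[
\bigl(B-\varepsilon(E_{j+1}+\dots+E_k),\ E_j\bigr),\qquad j=1,\dots,k,
\]
where $0<\varepsilon\ll1$. Since ampleness is an open condition, these are
indeed steps, and the perturbation does not affect their type.

In this way we get a chain of ideals $\cO_X=J_0\supset J_1\supset\cdots$ whose
successive quotients are the graded pieces of the steps, and $H^1(J_i(M))=0$ for
$i\ge1$. An ideal contained in $I_\xi$ is good. So by Lemma~\ref{ext},
\emph{$\cO_X$ is good provided that the chain reaches an ideal contained in
$I_\xi$, and all graded pieces up to that point are good.}

\begin{proof}[Proof of Theorem~\ref{second}]
Take $c=\frac12$. Then \eqref{vol} reads $L^3>216\ell$. Use the path $s\Theta$,
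$0\le s\le1$, which ends with $J(\Theta)\subset I_\xi$. By \eqref{theta} and the
nefness of $(m-c)L+Q$, it yields steps of type $Q$. Their graded pieces are good
by Proposition~\ref{step}\,(i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $c=\frac18$. Then \eqref{vol} reads $L^3>13824\ell$. Let $b\ge0$ be the
largest coefficient in $\Delta$ of a prime divisor containing the subscheme
$\xi$. We start along the path $s\Theta$, whose steps are again of type $Q$. As
long as $s\le1$ and $sb<1$, no surface containing $\xi$ occurs in a step. So all
these steps have good graded pieces, by Proposition~\ref{step}\,(i) and (iii).

\emph{Case 1. $b<1$.} We reach $s=1$ and $J(\Theta)\subset I_\xi$, so we are
done.

In the remaining cases $b\ge1$. Fix a prime divisor $F\supset\xi$ with
coefficient $b$ in $\Delta$, and let $E$ be its strict transform. If $E$ has
coefficient $1$ in $B$, then
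\begin{equation}\label{end}
J(B)\subset\cO_X(-F)\subset I_\xi .
\end{equation}

\emph{Case 2. $b\ge1$, and $L^2\cdot F\ge2$ or $L\cdot Q\cdot F\ge1$.} At the
jump $s=1/b$ we take $E$ first. The graded piece of this step is good by
Proposition~\ref{step}\,(ii) or (iv). By \eqref{end} we can stop there.

\emph{Case 3. $b\ge1$, $L^2\cdot F=1$ and $L\cdot Q\cdot F=0$.} As $P$ and
$-K_X$ are both nef, $F$ satisfies \eqref{special}. The divisor
$\frac1b\Delta-F$ is effective and does not contain $F$. Adding a general
effective $\bQ$-divisor in the class $(c-\gamma/b)L$, we obtain a divisor
$\Delta'$ as in Proposition~\ref{nef}. Put
\[
\eta=\frac{m-c}{12a+13c},\qquad s_1=\frac{1-\eta}{b},
\]
where $a=-L\cdot F^2\ge1$. Then $0<\eta<1$, and by Proposition~\ref{nef} the
divisor $(m-c)L-tF$ is nef for $0\le t\le\eta$.

We follow $s\Theta$ only up to $s=s_1$. Since $s_1b<1$, all graded pieces so far
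are good. We then continue along the path
\[
B_t=s_1\Theta+t\mu^*F,\qquad0\le t\le\eta .
\]
This is allowed, because $B_t$ is supported on $\Sigma$ and
\[
\mu^*(M-K_X)-B_t=\mu^*\bigl((m-c)L-tF+Q\bigr)+(c\mu^*L-s_1\Theta)
\]
is ample. Every component whose coefficient grows on this path is mapped into
$F$, and $Q-tF$ is nef on $F$ by Lemma~\ref{class}. Moreover
$\mu^*(cL+tF)-B_t=c\mu^*L-s_1\Theta$ is ample. So the steps at time $t$ are of
type $Q-tF$.

The steps belonging to exceptional divisors have good graded pieces by
Proposition~\ref{step}\,(i). The coefficient of $E$ in $B_t$ is $1-\eta+t$. So
there is exactly one other step, and it occurs at $t=\eta$. For this step
\[
L\cdot(Q-\eta F)\cdot F=\eta a\ge\frac{m-c}{12+13c}>\frac{m-c}{14},
\]
so its graded piece is good by Proposition~\ref{step}\,(iv). Finally
$J(B_\eta)\subset I_\xi$ by \eqref{end}. This completes the proof.
\end{proof}

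\begin{proof}[Proof of Corollary~\ref{bounded}]
Apply Theorem~\ref{main} with $P$ a non-negative multiple of $L$. It shows that
every exception has $L^3\le27648$. Since $-K_X$ and $K_X+6L$ are nef, we also
have $0\le-K_X\cdot L^2\le6L^3$. So the two leading coefficients of the Hilbert
polynomial of $(X,L)$ take finitely many values. By \cite{KM} only finitely many
Hilbert polynomials occur, and by \cite{Mat} the smooth polarized varieties with
a given Hilbert polynomial form a bounded family.
\end{proof}

\begin{ex}\label{sharp}
Let $X\to\bP^2$ be a smooth Weierstrass fibration with $K_X\sim0$. Let $\sigma$
be its zero section and $h$ the pull-back of a line. The divisor $\sigma+3h$ is
nef and relatively ample. So $L=\sigma+kh$ is ample for $k\ge4$, and
$L^3=3k^2-9k+9$ is unbounded. As $L$ has degree one on the elliptic fibres,
$|L|$ is not free and $2L$ is not very ample.
\end{ex}

\begin{ex}\label{octic}
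Let $X$ be the double cover of $\bP^3$ branched along a smooth surface of degree
$8$, and let $L$ be the pull-back of a plane. Then $K_X\sim0$ and $L^3=2$. All
sections of $3L$ come from $\bP^3$, so $3L$ is not very ample.
\end{ex}

\end{document}
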